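\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{\textbf{A monotonicity formula and entire solutions of Monge-Amp\`ere equations singular along a hyperplane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension and for every $-1<\alpha<0$, each entire convex Alexandrov solution of $\det D^2u=|x_1|^\alpha$ is the sum of a multiple of $|x_1|^{2+\alpha}$ and a quadratic polynomial. No growth or symmetry is assumed. This extends the singular case of a two-dimensional theorem of Jin and Xiong to all dimensions. The proof rests on a new monotonicity formula for a weighted volume product, which is adapted to the anisotropic scaling of the equation. The classification persists for small positive $\alpha$; we do not settle the remaining positive exponents.

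As applications, we show that the leading behavior at infinity is rigid under perturbations of the measure by finite mass, and we obtain the optimal interior regularity for densities that blow up like a power of the distance to a hyperplane.

\medskip
\noindent{\it Keywords}: Monge-Amp\`ere equation, entire solution, Liouville theorem, monotonicity formula, singular density.

\medskip
\noindent{\it MSC (2020)}: Primary 35J96; Secondary 35B53, 35B65.
\end{abstract}

\section{Introduction}

This paper is concerned with the following question. If the Monge-Amp\`ere measure of an entire convex function depends on only one variable, must the function be quadratic in the other variables?

For Lebesgue measure $\LL$, the answer is the J\"orgens-Calabi-Pogorelov theorem \cite{Jo,Cal,Po}. Jin-Tu-Xiong \cite{JTX} recently showed that, for $n\ge3$, quadratic behavior at infinity survives every perturbation of $\LL$ by finite mass. We consider a measure that is not a perturbation of $\LL$ at any scale.

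Write points of $\R^n$ as $X=(t,x)\in\R\times\R^{n-1}$, and let $\M u$ be the Monge-Amp\`ere measure of a convex function $u$. For $\alpha>-1$, put $\mu=|t|^\alpha\LL$. We study
\begin{equation}\label{eq:main}
\det D^2u=|t|^\alpha\quad\text{in }\R^n
\end{equation}
in the Alexandrov sense, that is, $\M u=\mu$. For a positive definite symmetric $(n-1)\times(n-1)$ matrix $A$ and $\omega\in\R^{n-1}$, the \emph{model}
\[
P_{A,\omega}(t,x)=\frac12(x-t\omega)^\top A(x-t\omega)+\frac{\Phi(t)}{\det A},
\qquad \Phi(t)=\frac{|t|^{2+\alpha}}{(1+\alpha)(2+\alpha)},
\]
is a solution. Our main result says that there are no others.

\begin{Theorem}\label{thm:liouville}
Suppose $n\ge2$ and $-1<\alpha<0$. Then every convex solution of \eqref{eq:main} is the sum of a model $P_{A,\omega}$ and an affine function. Moreover, there is $\alpha_0(n)>0$ such that the same holds for $0\le\alpha<\alpha_0(n)$.
\end{Theorem}

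For $n=2$ and all $\alpha>-1$, this is a theorem of Jin-Xiong \cite{JX}; another proof is due to Wang-Zhou \cite{WZ}. The planar equation arises as a blow-up limit in the work of Daskalopoulos-Savin \cite{DS} on the Weyl problem. Both proofs use the partial Legendre transform $w$ of $u$ in $x$, which solves
\begin{equation}\label{eq:w}
w_{tt}+|t|^\alpha\det D_y^2w=0 .
\end{equation}
This equation is linear only when $n=2$. The classical proof for $\alpha=0$ does not extend either. Pogorelov's estimate bounds $D_x^2u$ from above, but it cannot be applied in the $t$ direction, so it does not prevent $D^2_xu$ from degenerating.

Theorem \ref{thm:liouville} covers the whole singular range. It does not cover $\alpha\ge\alpha_0(n)$, and $\alpha_0(n)$ is obtained by compactness.

Our first application concerns the finite defect regime of \cite{JTX}, with $\mu$ in place of $\LL$.

\begin{Theorem}\label{thm:defect}
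Suppose $n\ge2$ and $-1<\alpha<0$. Let $u:\R^n\to\R$ be convex with $|\M u-\mu|(\R^n)<\infty$. Then there are a unique model $P_{A,\omega}$ and a number $\kappa>0$ such that
\[
u(X)=P_{A,\omega}(X)+O\big(P_{A,\omega}(X)^{1-\kappa}\big)\quad\text{as }|X|\to\infty .
\]
\end{Theorem}

Unlike the estimates in \cite{JTX}, this identifies only the leading term. Our second application is local.

\begin{Theorem}\label{thm:reg}
Suppose $n\ge2$ and $-1<\alpha<0$. Let $u$ be a strictly convex solution of $\det D^2u=g(X)|t|^\alpha$ in a convex domain $\Omega$, where $g$ is positive and H\"older continuous. Then for every $\Omega'\Subset\Omega$ there is $C>0$ such that
\begin{equation}\label{eq:hess}
C^{-1}\operatorname{diag}(|t|^\alpha,I_{n-1})\le D^2u\le C\operatorname{diag}(|t|^\alpha,I_{n-1})\quad\text{in }\Omega'\setminus\{t=0\}.
\end{equation}
In particular, $u\in C^{1,1+\alpha}_{\rm loc}(\Omega)$.
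\end{Theorem}

The models show that this exponent is optimal. Caffarelli's theory for doubling measures \cite{C3} gives $C^{1,\delta}$ regularity for some small $\delta$.

Let us place these results among other Liouville theorems. Caffarelli-Li treated compactly supported perturbations \cite{CL1} and periodic densities \cite{CL2}, and Jin-Li-Tran-Tu \cite{JLTT} treated periodic measures. In those settings the measure looks like a multiple of $\LL$ at large scales. Weighted equations on half-spaces and orthants are studied by Savin \cite{S2}, Jhaveri-Savin \cite{JS}, and Li-Liu-Ma-Zhang \cite{LLMZ}. There the weight degenerates on the boundary of the domain. In \eqref{eq:main} the hyperplane is interior, and no data are given on it.

The main step in our proof is that, for $-1<\alpha<0$, the quantity
\begin{equation}\label{eq:F}
\F_u(h)=\frac1{h^n}\left[\min_{c\in\R}\int_\R|t|^\alpha e^{-ct}\Big(\int_{\R^{n-1}}e^{-u(t,x)/h}\ud x\Big)^{1+\alpha}\ud t\right]^{\frac1{1+\alpha}}\int_{\R^n}e^{-u^*(Y)/h}\ud Y
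\end{equation}
is nonincreasing in $h$, and has a critical point only if $u$ is a model. Here $u\ge u(0)=0$, and $u^*$ is the Legendre transform. The quantity is invariant under all linear maps that preserve $\{t=0\}$. It therefore stays bounded even if the sections of $u$ become eccentric.

The closest earlier tool is the monotonicity formula of Collins-Tong \cite{CT}; see also Yuan \cite{Yu}. That formula is constant on solutions that are homogeneous under isotropic dilations, which the models are not. A different formula, for the obstacle problem, is due to Jin-Mooney-Sen-Tu-Xiong \cite{JMSTX}. For $\alpha=0$, \eqref{eq:F} is a variant of the functional volume product \cite{AKM}, whose monotonicity along a heat flow was proved by Nakamura-Tsuji \cite{NT}. We also borrow the moment measure of Cordero-Erausquin and Klartag \cite{CK}, and the relation between moment maps and Stein kernels found by Fathi \cite{Fa}. The sign of $\alpha$ enters through the Brascamp-Lieb inequality \cite{BL}. It bounds the convexity of a marginal from below, and this bound appears with the factor $-\alpha$.

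The paper is organized as follows. Section \ref{sec:sections} collects facts about sections. Section \ref{sec:oned} proves a one-dimensional inequality, from which Section \ref{sec:mono} derives the monotonicity formula. Section \ref{sec:decay} contains a decay estimate near the models. The main results are proved in Section \ref{sec:proofs}.

\section{Sections and compactness}\label{sec:sections}

In this section $-1<\alpha\le1$, and constants depend only on $n$ and a lower bound for $1+\alpha$. Throughout the paper,
\[
\beta=1+\alpha,\qquad a=\frac1{1+\beta},\qquad P=P_{I,0},\qquad Q_h=\{P<h\}.
\]
Let $\G$ be the group of invertible maps $T(t,x)=(\tau t,Bx+t\omega)$ with $\tau>0$. Let $\G_h$ consist of those with $\tau^\alpha(\det T)^2=h^n$. It contains the dilation $\delta_h(t,x)=(h^at,h^{1/2}x)$, and $\G_h\G_{h'}=\G_{hh'}$. For $T\in\G_h$ and every Borel set $E$ with $\mu(E)>0$,
\begin{equation}\label{eq:scale}
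\frac{\M(h^{-1}u\circ T)(E)}{\mu(E)}=\frac{\M u(TE)}{\mu(TE)} .
\end{equation}
The models are exactly the functions $hP\circ T^{-1}$ with $T\in\G_h$. Every ellipsoid centered at $0$ is $TB_1$ for some $T\in\G$.

If a bounded convex open set $E$ has width $d$ in the $t$ direction, its slices have volume at most $n|E|/d$. It follows that $\mu(E)$ is comparable to $|E|(\sup_E|t|)^\alpha$. Hence $\mu$ is \emph{doubling}: $\mu(E)\le D\mu(E')$ whenever $E'\subset E$ is homothetic to $E$ with ratio $1/2$.

We will use the following results of Caffarelli; see also \cite{Gu}.

\begin{Theorem}[{\cite{C1,C2,C3}}]\label{thm:caf}
Let $u$ be convex in $\Omega$, and let $\M u$ be nonzero and doubling.
\begin{itemize}
\item[(i)] If the set where $u$ agrees with a supporting plane contains two points, then it has no extreme point in $\Omega$.
\item[(ii)] If $u$ is strictly convex, then $u\in C^1$. Where the density of $\M u$ is also positive and $C^\gamma$ (respectively, smooth), $u$ is $C^{2,\gamma}$ (respectively, smooth), with interior estimates on normalized sections.
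\end{itemize}
\end{Theorem}

An entire solution of \eqref{eq:main} is therefore strictly convex. Otherwise its graph would contain a line, and $\M u$ would vanish. So it is $C^1$, and it is smooth for $t\ne0$.

We call a convex function $u$ on $\Omega\ni0$ \emph{centered} if $u\ge u(0)=0$. For such $u$, put
\[
S_h=\{u<h\},\qquad \eta(h)=\frac{|\M u-\mu|(S_h)}{\mu(S_h)} .
\]
The next two lemmas are standard when $\eta=0$.

\begin{Lemma}\label{lem:section}
There are $\eta_0,c,C>0$ with the following property. If $u$ is centered, $S_h\Subset\Omega$ and $\eta(h)\le\eta_0$, then $(1+c)S_{h/2}\subset S_h$, and there is $T\in\G_h$ with
\begin{equation}\label{eq:normal}
B_c\subset T^{-1}S_h\subset B_C .
\end{equation}
\end{Lemma}

\begin{proof}
By John's lemma, a linear map takes $S_h$ to a set $S$ with $B_1(Z)\subset S\subset B_n(Z)$. Let $\tilde u$ be $u/h-1$ in the new coordinates, and let $S'$ be the dilation of $S$ by $1/2$ about $Z$. If $\eta_0\le1/(2D)$, doubling gives $\M\tilde u(S)\le4D\,\M\tilde u(S')$. The right side is bounded, because $\nabla\tilde u$ is bounded on $S'$.

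Alexandrov's maximum principle reads
\[
|\tilde u(X)|^n\le C\operatorname{dist}(X,\partial S)\,\M\tilde u(S).
\]
It shows that $\M\tilde u(S)\ge c$, and that $\{\tilde u\le-1/2\}$ has distance at least $c$ from $\partial S$. Thus $(1+c)S_{h/2}\subset S_h$, the product $|S_h|\,\mu(S_h)$ is comparable to $h^n$, and $S_h$ is comparable to an ellipsoid $TB_1$ with $T\in\G$. Since $|TB_1|\,\mu(TB_1)$ is a fixed multiple of $\tau^\alpha(\det T)^2$, a bounded dilation puts $T$ in $\G_h$.
\end{proof}

\begin{Lemma}\label{lem:compact}
Let $\alpha_j\to\alpha$ and $L_j\to\infty$. Let $u_j$ be centered in $\Omega_j$, with $\{u_j<L_jh_j\}\Subset\Omega_j$ and $\eta_j\to0$ uniformly on $[h_j,L_jh_j]$. Here $\eta_j$ and $\G_{h_j}$ are defined with the exponent $\alpha_j$. If $T_j\in\G_{h_j}$ satisfies \eqref{eq:normal}, then a subsequence of $h_j^{-1}u_j\circ T_j$ converges locally uniformly to a centered solution of \eqref{eq:main}.
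\end{Lemma}

\begin{proof}
Fix $k$ and let $j$ be large. By Lemma \ref{lem:section} and convexity, the section of height $2^k$ of the rescaled function lies between $(1+c)^kB_c$ and $2^kB_C$. So a subsequence converges on $\R^n$. The equation follows from \eqref{eq:scale} and the weak continuity of $\M$.
\end{proof}

Let $\K$ be the set of centered solutions of \eqref{eq:main} with $u\le1$ in $B_c$ and $u\ge1$ outside $B_C$, where $c,C$ are as in \eqref{eq:normal}. By the preceding proof, $\K$ is compact under locally uniform convergence. For every centered entire solution $u$ and every $h>0$, there is $T\in\G_h$ with $h^{-1}u\circ T\in\K$.

\begin{Lemma}\label{lem:growth}
There are $c,C>0$ such that every $u\in\K$ satisfies
\[
c|X|^{1+c}-C\le u(X)\le C(1+|X|)^C,\qquad cu\le X\cdot\nabla u-u\le Cu .
\]
\end{Lemma}

\begin{proof}
Lemma \ref{lem:section} gives $u(2X)\le Cu(X)$. Both upper bounds follow, since $X\cdot\nabla u\le u(2X)$.

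As $r\downarrow0$, the quotient $u(rX)/r$ decreases to $0$, because $u\in C^1$. By Dini's theorem, this is uniform on the compact set $\{(u,X):u\in\K,\ u(X)=1\}$. After rescaling, there is a fixed $r\in(0,1)$ with $u(rX)\le\frac r2u(X)$ for all $X$. Iterating gives the first lower bound. The second follows from $u(rX)\ge u(X)-(1-r)X\cdot\nabla u(X)$.
\end{proof}

\section{A one-dimensional inequality}\label{sec:oned}

The following lemma controls the error caused by the anisotropy. We write $\phi''$ for the almost everywhere second derivative of a convex function $\phi$. Thus $\mathrm{d}\phi'\ge\phi''\mathrm{d}t$ as measures.

\begin{Lemma}\label{lem:oned}
Let $0<\beta<1$. Let $\phi\in C^1(\R)$ be convex, of polynomial growth, and tend to $+\infty$ at $\pm\infty$. Let $q$ be the probability density proportional to $|t|^{\beta-1}e^{-\beta\phi}$, and let $p$ be a probability density with finite moments of all orders. Assume that $\int tp=\int tq=0$, and put
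\[
b(t)=\int_t^\infty\tau p(\tau)\ud\tau .
\]
Suppose that $m\ge0$ is measurable and
\begin{equation}\label{eq:constraints}
p\ge qm^2,\qquad b\phi''\ge qm^2\quad\text{a.e.}
\end{equation}
Then
\[
J:=4\int(p+q-2qm)\ud t+(1-\beta)\int(p-q)\phi\ud t\ge0 .
\]
If $J=0$, then both inequalities in \eqref{eq:constraints} are equalities almost everywhere.
\end{Lemma}

\begin{proof}
We may assume $\phi(0)=0$. Put $\lambda=(1-\beta)/(1+\beta)$. Then $\lambda=2a-1$, $\frac12<a<1$, and $\lambda\le a$.

\step{Step 1. We have $\beta\phi>-1$.}
Otherwise, after a linear change of $t$ in $\phi$, we have $\beta\phi(1)=-1$. By convexity, $\beta\phi\le-t$ on $[0,1]$ and $\beta\phi\ge|t|$ on $(-\infty,0]$. Hence
\[
\int_0^\infty t^\beta e^{-\beta\phi}\ud t>\int_0^1te^t\ud t=1\ge\Gamma(1+\beta)\ge\int_{-\infty}^0|t|^\beta e^{-\beta\phi}\ud t .
\]
This contradicts $\int tq=0$.

\step{Step 2. Two integrations by parts.}
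Define
\[
\sigma=t\phi'-\phi\ge0,\qquad \chi=\frac\sigma{1+\sigma}\in[0,1),\qquad \xi=\frac{\beta\phi-\sigma}{1+\sigma}.
\]
By Step 1, $1+\xi=(1+\beta\phi)/(1+\sigma)>0$. Note that $\mathrm{d}\sigma=t\ud\phi'$.

The function $\Xi=\phi'+\chi(\beta\phi-\sigma)/t$ extends continuously to $t=0$. It satisfies
\[
(1+\beta)\phi=t\,\Xi+\xi,\qquad
\mathrm{d}\Xi=(1-\chi)(1+\xi)\ud\phi'+\frac{\chi\sigma}{at^2}\ud t\ge0 .
\]
Since $\int tp=0$, Fubini's theorem gives $\int t\,\Xi\,p\ud t=\int b\ud\Xi$. As $b\ge0$, we obtain
\begin{equation}\label{eq:pside}
(1+\beta)\int p\phi\ge\int p\,\xi+\int b\Big[(1-\chi)(1+\xi)\phi''+\frac{\chi\sigma}{at^2}\Big].
\end{equation}

Next, $(tq)'=\beta q(1-t\phi')$, so $\int t\phi'q=1$. Therefore
\begin{equation}\label{eq:qside1}
(1+\beta)\int q\phi=1+\int q\,\frac{\xi}{1-\chi}.
\end{equation}
Let $\Theta=\Theta(\xi)=\xi-\frac\lambda2\min\{\xi,0\}^2$. This is a $C^1$ function of $\xi$ with $\Theta'\ge1$. We have
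\[
\beta t\phi'=\frac{\xi+\chi/a}{1-\chi},\qquad
t\ud\xi=\Big(\xi+\frac\chi a\Big)\mathrm{d}t-(1-\chi)(1+\xi)t^2\ud\phi' .
\]
The function $tq\Theta$ vanishes at $0$ and at $\pm\infty$. Expand the identity $0=-a\int\mathrm{d}(tq\Theta)$, using $a\beta=1-a$. The coefficient of $\mathrm{d}\phi'$ is nonnegative, so dropping its singular part gives
\begin{equation}\label{eq:qside2}
0\ge\int q\Big[a(1-\chi)(1+\xi)\Theta't^2\phi''-(a\xi+\chi)\Theta'-(2-a)\Theta+\frac{1+a\xi}{1-\chi}\Theta\Big].
\end{equation}
All terms without $\phi''$ are integrable by the growth assumptions.

Since $\sigma(1-\chi)=\chi$, the arithmetic-geometric mean inequality and \eqref{eq:constraints} give
\[
\frac{b\chi\sigma}{at^2}+qa(1-\chi)(1+\xi)\Theta't^2\phi''\ge2q\chi m\sqrt{(1+\xi)\Theta'} .
\]
We combine this with \eqref{eq:pside}--\eqref{eq:qside2}, writing the constant $1$ in \eqref{eq:qside1} as $\int p$. The result is
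\begin{equation}\label{eq:decomp}
\frac J\lambda\ge\int\Big(\frac4\lambda+\xi-1\Big)(p-qm^2)+\int(1-\chi)(1+\xi)(b\phi''-qm^2)+\int qE,
\end{equation}
where
\[
E=\frac4\lambda(m-1)^2+2\xi m^2-\chi\big(m\sqrt{1+\xi}-\sqrt{\Theta'}\big)^2-a\xi\Theta'-(2-a)\Theta+\frac{(1+a\xi)\Theta-\xi}{1-\chi}.
\]
The weights in the first two integrals of \eqref{eq:decomp} are positive. It therefore remains to prove $E\ge0$. Write
\[
E=E_2(m-1)^2+E_1(m-1)+E_0 .
\]
We show that $E_2>0$ and $E_0\ge E_1^2/(4E_2)$.

\step{Step 3. The case $\xi\ge0$.}
Here $\Theta=\xi$. Put $\delta=\sqrt{1+\xi}-1$. Then $0\le\delta\le\xi/2$ and $\delta\sqrt{1+\xi}\le\xi$. We find
\begin{gather*}
E_2=\frac4\lambda+2\xi-\chi(1+\xi)\ge\frac4a-\chi,\qquad
|E_1|=\big|4\xi-2\chi\delta\sqrt{1+\xi}\big|\le4\xi,\\
E_0=\frac{a\xi^2}{1-\chi}-\chi\delta^2 .
\end{gather*}
Consequently,
\[
E_0-\frac{E_1^2}{4E_2}\ge\xi^2\Big(\frac a{1-\chi}-\frac a{1-\chi/4}-\frac\chi4\Big)\ge\xi^2\chi\,\frac{3a-1}4\ge0 .
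\]

\step{Step 4. The case $\xi<0$.}
Put $z=-\xi\in(0,1)$ and $\vartheta=\lambda/2\in(0,\frac12)$, so that $a=\frac12+\vartheta$. Then $\Theta=-z-\vartheta z^2$ and $\Theta'=1+2\vartheta z$. Let
\[
\delta=\sqrt{1+2\vartheta z}-\sqrt{1-z}=\frac{2az}{\sqrt{1+2\vartheta z}+\sqrt{1-z}} .
\]
We have $\delta\sqrt{1-z}\le z$, and
\begin{gather*}
E_2=\frac2\vartheta-2z-\chi(1-z)\ge\frac2\vartheta-1-z,\qquad
|E_1|=\big|4z-2\chi\delta\sqrt{1-z}\big|\le4z,\\
E_0=(2+a)\vartheta z^2+\frac{(\frac12+a\vartheta z)z^2}{1-\chi}-\chi\delta^2 .
\end{gather*}
The square of the denominator of $\delta$ is at least
\[
(1+2\vartheta z)+3(1-z)=4(1-z)+2az .
\]
By the convexity of $r\mapsto1/r$, this gives $\delta^2\le z^2\big((1-z)a^2+2az\big)$. Also, $\frac1{1-\chi}\ge\frac34+\frac94\chi$. Hence it suffices to prove
\begin{equation}\label{eq:last}
(2+a)\vartheta+\Big(\frac12+a\vartheta z\Big)\Big(\frac34+\frac94\chi\Big)-\chi\big((1-z)a^2+2az\big)\ge\frac{4\vartheta}{2-\vartheta(1+z)} .
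\end{equation}
The left side is affine in $z$ and the right side is convex. So we only need to check $z=0$ and $z=1$.

At $z=0$, the left side is at least $\frac38+\frac52\vartheta$, and the right side is at most $\frac83\vartheta$. At $z=1$, the right side is at most $4\vartheta$, and the left side equals
\[
4\vartheta+\frac{3-9\vartheta+14\vartheta^2}8+\chi\,\frac{1-7\vartheta+18\vartheta^2}8 .
\]
Both quadratic polynomials have negative discriminant, so they are positive. This proves \eqref{eq:last} and the lemma.
\end{proof}

\section{A monotonicity formula}\label{sec:mono}

In this section $-1<\alpha<0$, and $u$ is a centered solution of \eqref{eq:main}. The bounds of Lemma \ref{lem:growth} hold for $u$, with constants that may depend on $u$. Thus the integrals in \eqref{eq:F} converge, and the minimum is attained at a unique $c$.

Let $T\in\G$ and $\tilde u=h^{-1}u\circ T$. Passing from $(u,h)$ to $(\tilde u,1)$ divides the power of the bracket in \eqref{eq:F} by $|\det T|$, and multiplies the last integral by $h^{-n}|\det T|$. Hence
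\begin{equation}\label{eq:inv}
\F_u(h)=\F_{h^{-1}u\circ T}(1)\quad\text{for all }T\in\G,\ h>0 .
\end{equation}

\begin{Theorem}\label{thm:mono}
The function $\F_u$ is differentiable and $\F_u'\le0$. If $\F_u'(h)=0$ for some $h>0$, then $u$ is a model.
\end{Theorem}

\begin{proof}
By \eqref{eq:inv} and \eqref{eq:scale}, it suffices to consider $h=1$.

\step{Step 1. Two probability densities.}
Let $\beta c_0$ be the minimizing value of $c$ in \eqref{eq:F}, and put
\[
\phi(t)=c_0t-\log\int e^{-u(t,x)}\ud x .
\]
This function is $C^1$, superlinear and of polynomial growth. It is convex by Pr\'ekopa's theorem \cite{Pr}. Let $q$ be the probability density proportional to $|t|^\alpha e^{-\beta\phi}$. The minimality of $c_0$ gives $\int tq=0$.

Let $v=X\cdot\nabla u-u=u^*\circ\nabla u$. Define
\[
U(t,x)=q(t)\,\frac{e^{-u(t,x)}}{\int e^{-u(t,\cdot)}},\qquad
V(t,x)=\frac{|t|^\alpha e^{-v(t,x)}}{\mathcal V},\qquad
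\mathcal V=\int e^{-u^*}\ud Y .
\]
The map $\nabla u$ is a homeomorphism of $\R^n$ with inverse $\nabla u^*$, and it pushes $\mu$ forward to $\LL$. So both $U$ and $V$ are probability densities on $\R^n$. The $t$-marginal of $U$ is $q$. Let $p$ be the $t$-marginal of $V$.

Both densities have finite moments of all orders. For $V$ this follows from $v\ge cu$. For $U$, Jensen's inequality applied to $e^{u/2}$ shows that the mean of $u$ on the slice at $t$ grows at most polynomially in $t$, and the higher moments are handled in the same way.

\step{Step 2. The derivative of $\F_u$.}
The minimizer in \eqref{eq:F} is nondegenerate, so its variation does not contribute to the derivative. Thus
\begin{equation}\label{eq:deriv}
\frac{\F_u'(1)}{\F_u(1)}=\int uU+\int vV-n .
\end{equation}
Write $Y=(s,y)$. Integration by parts in $Y$ gives
\[
\int tV=\frac1{\mathcal V}\int u^*_se^{-u^*}=0,\qquad
\int(u+v)V=\frac1{\mathcal V}\int Y\cdot\nabla u^*\,e^{-u^*}=n .
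\]
Integration by parts in $x$, together with $\int t\phi'q=1$ and $\int tq=0$, gives
\[
\int(u+v)U=\int(x\cdot\nabla_xu+tu_t)\,U=n-1+\int t(\phi'-c_0)q\ud t=n .
\]
The factors $|t|^\alpha$ in $U$ and $V$ cancel in the quotient, and
\[
\log\frac VU=u-v-(1-\beta)\phi+c_0t+\text{constant}.
\]
We integrate this against $V-U$ and use \eqref{eq:deriv}. This yields the identity
\begin{equation}\label{eq:identity}
-2\,\frac{\F_u'(1)}{\F_u(1)}=\int(V-U)\log\frac VU\ud X+(1-\beta)\int(p-q)\phi\ud t .
\end{equation}
Define $m(t)$ by $qm=\int\sqrt{UV}\ud x$. Since
\[
(V-U)\log(V/U)\ge4(\sqrt V-\sqrt U)^2,
\]
the right side of \eqref{eq:identity} is at least the quantity $J$ of Lemma \ref{lem:oned}. It remains to verify \eqref{eq:constraints}. The first inequality, $p\ge qm^2$, is the Cauchy-Schwarz inequality on each slice.

\step{Step 3. The inequality $b\phi''\ge qm^2$.}
For $t\ne0$, put
\[
N=u_{tt}-\nabla_xu_t\cdot(D_x^2u)^{-1}\nabla_xu_t=\frac{|t|^\alpha}{\det D_x^2u}>0 .
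\]
We claim that, for almost every $t$,
\begin{equation}\label{eq:two}
q\phi''\ge\int UN\ud x,\qquad b=\int\frac VN\ud x .
\end{equation}

For the first assertion, let $\phi_R(t)=-\log\int_{|x|<R}e^{-u}\ud x$. Let $\langle\cdot\rangle_R$ be the mean with respect to $e^{-u}\mathrm{d}x$ on this ball. The Brascamp-Lieb inequality \cite{BL} states that
\[
\langle\zeta^2\rangle_R-\langle\zeta\rangle_R^2\le\big\langle\nabla_x\zeta\cdot(D_x^2u)^{-1}\nabla_x\zeta\big\rangle_R
\]
for smooth $\zeta$. Taking $\zeta=u_t$, we find for $t\ne0$ that
\[
\phi_R''=\langle u_{tt}\rangle_R-\langle u_t^2\rangle_R+\langle u_t\rangle_R^2\ge\langle N\rangle_R .
\]
As $R\to\infty$, $\phi_R\to\phi-c_0t$ locally uniformly. Testing against nonnegative functions in $C_c^\infty(\R\setminus\{0\})$ and using Fatou's lemma proves the first assertion.

For the second, fix $\tau\ne0$. For each $y$, the function $s\mapsto u^*_s(s,y)$ increases from $-\infty$ to $\infty$. Let $s(y)$ be the point where it equals $\tau$. Then
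\[
\mathcal V\,b(\tau)=\int_{\{u_s^*>\tau\}}u_s^*e^{-u^*}\ud s\ud y=\int e^{-u^*(s(y),y)}\ud y=\int\big(e^{-v}\det D_x^2u\big)(\tau,x)\ud x .
\]
In the last step we substituted $y=\nabla_xu(\tau,x)$, which is a diffeomorphism of $\R^{n-1}$. This proves \eqref{eq:two}.

Now the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:CS}
(qm)^2\le\int UN\ud x\int\frac VN\ud x\le q\phi''b .
\end{equation}
Lemma \ref{lem:oned} therefore applies, and $\F_u'(1)\le0$.

\step{Step 4. The case of equality.}
Suppose $\F_u'(1)=0$. Then $J=0$, so $p=qm^2=b\phi''$ almost everywhere. For almost every $t$, the first equality shows that $U/V$ is independent of $x$. The second gives equality in \eqref{eq:CS}, so $N^2U/V$ is independent of $x$. Hence $\det D_x^2u$ is independent of $x$. By continuity, this holds for every $t\ne0$.

By the J\"orgens-Calabi-Pogorelov theorem in $\R^{n-1}$, which is trivial if $n=2$, $u(t,\cdot)$ is a quadratic polynomial for $t\ne0$. By continuity, so is $u(0,\cdot)$. These polynomials are strictly convex, and their coefficients are $C^1$ in $t$. The Legendre transform of $u$ in $x$ thus has the form
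\[
w(t,y)=\frac12y^\top B(t)y+k(t)\cdot y-\Psi(t),
\]
with $B,k,\Psi\in C^1(\R)$ and $B(t)>0$.

For $t\ne0$ we have $w_{tt}=-N$, which is \eqref{eq:w}. It gives $B''=0$, $k''=0$ and $\Psi''=|t|^\alpha\det B$. So $B$ and $k$ are affine on $\R$. Since $B(t)>0$ for all $t$, the matrix $B$ is constant. It follows that $u$ is $P_{B^{-1},k'}$ plus an affine function. This function vanishes, because $u$ is centered.
\end{proof}

\section{A quantitative decay estimate}\label{sec:decay}

Fix $\alpha_*\in(-1,0]$. In this section, constants depend only on $n$ and $\alpha_*$, and $\alpha$ is close to $\alpha_*$. We follow the perturbation method of Caffarelli \cite{C2} and Savin \cite{S1}. The linearized equation is the Grushin equation used in \cite{DS,JX} for $n=2$.

\begin{Lemma}\label{lem:flat}
There are $\theta\in(0,\frac14)$ and $\bar\eps,C_0>0$ with the following property. Suppose $|\alpha-\alpha_*|\le\bar\eps$, and $u$ is convex with
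\[
\M u=\mu,\qquad |u-P|\le\eps\le\bar\eps\quad\text{in }Q_1 .
\]
Then there are $A$, $\omega$ with $|A-I|+|\omega|\le C_0\eps$, and an affine function $\ell$, such that
\[
|u-\ell-P_{A,\omega}|\le\theta\eps/2\quad\text{in }Q_{2\theta}.
\]
\end{Lemma}

\begin{proof}
The constants $\theta$ and $C_0$ are chosen in Step 2. Suppose that the conclusion fails along a sequence $u_j$ with $\alpha_j\to\alpha_*$ and $\eps_j\to0$. Put $\psi_j=(u_j-P)/\eps_j$, where $P$ and $\Phi$ have the exponent $\alpha_j$.

For large $j$, the contact sets of $u_j$ through points of $Q_{1/2}$ are compactly contained in $Q_1$. By Theorem \ref{thm:caf}, $u_j$ is strictly convex and $C^1$ in $Q_{1/2}$, and $u_j-P\to0$ smoothly on compact subsets of $Q_{1/2}\setminus\{t=0\}$. There $\psi_j$ solves a linear equation with smoothly convergent coefficients. So a subsequence converges locally uniformly, for $t\ne0$, to a solution of
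\begin{equation}\label{eq:lin}
\psi_{tt}+|t|^{\alpha_*}\Delta_x\psi=0,\qquad|\psi|\le1 .
\end{equation}

\step{Step 1. The equation holds across $\{t=0\}$.}
Work in a fixed small cylinder about $0$. Write the Legendre transform of $u_j$ in $x$ as
\[
w_j=\tfrac12|y|^2-\Phi(t)-\eps_j\tilde\psi_j,\qquad
\tilde\psi_j(t,y)=\min_x\Big(\frac{|x-y|^2}{2\eps_j}+\psi_j(t,x)\Big).
\]
Then $\tilde\psi_j\in C^1$, $|\tilde\psi_j|\le1$, and $\tilde\psi_j\to\psi$ for $t\ne0$. By \eqref{eq:w}, for $t\ne0$,
\[
\partial_{tt}\tilde\psi_j=-|t|^{\alpha_j}G^{kl}\partial_{kl}\tilde\psi_j,\qquad
G=\int_0^1\operatorname{Cof}\big((1-r)I+rD_y^2w_j\big)\ud r .
\]
The matrix $G$ is divergence free in $y$, and $0\le G\le\det(I+D_y^2w_j)\,I$. By the area formula, its integral over each slice is uniformly bounded. Hence, for every test function $\zeta(y)$,
\[
\Big|\frac{\mathrm{d}^2}{\mathrm{d}t^2}\int\zeta\tilde\psi_j\ud y\Big|=|t|^{\alpha_j}\Big|\int\tilde\psi_jG^{kl}\zeta_{kl}\ud y\Big|\le C_\zeta|t|^{\alpha_j}.
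\]
So $t\mapsto\int\zeta\psi\ud y$ is $C^1$ across $0$. Thus \eqref{eq:lin} holds in the sense of distributions in the cylinder.

\step{Step 2. Expansion of $\psi$.}
Mollify $\psi$ in $x$, and test \eqref{eq:lin} with $\zeta^2\psi$, where $\zeta$ is a cutoff with $\zeta_t=0$ near $t=0$. This gives
\[
\int\zeta^2|t|^{\alpha_*}|\nabla_x\psi|^2\le C\int_{\operatorname{supp}\zeta}|t|^{\alpha_*}\psi^2 .
\]
The $x$-derivatives of $\psi$ solve the same equation. So each of them is bounded in $L^2(|t|^{\alpha_*})$ on a smaller cylinder. By the Sobolev inequality in $x$ and integration of \eqref{eq:lin} in $t$, all $\partial_x^k\psi$ and $\partial_t\partial_x^k\psi$ are bounded near $0$. Therefore
\[
\psi(t,x)=\psi(0,x)+t\psi_t(0,x)-\Phi(t)\Delta_x\psi(0,x)+O(|t|\Phi(t)),
\]
where now $\Phi$ has the exponent $\alpha_*$.

In $Q_{2\theta}$ we have $|t|+|x|\le C\theta^{1/2}$, because $\alpha_*\le0$. Expanding in $x$, we obtain
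\begin{equation}\label{eq:taylor}
\Big|\psi-\ell-\frac12x^\top Hx-t\,\omega\cdot x+(\operatorname{tr}H)\Phi\Big|\le C\theta^{3/2}\quad\text{in }Q_{2\theta},
\end{equation}
with $\ell$ affine and $|H|+|\omega|\le C_0$. Fix $\theta$ so that $C\theta^{3/2}\le\theta/4$. We may assume that \eqref{eq:taylor} holds in $Q_{3\theta}$.

\step{Step 3. Uniform convergence near $\{t=0\}$.}
Fix $x_0$ near $0$ and small $r,d>0$, and put $L=4n/r^2$. In the cylinder $\{|t|<d,\ |x-x_0|<r\}$, consider
\[
P+\eps_j\psi(0,x_0)\pm\eps_j\Big[\frac{2|x-x_0|^2}{r^2}+C(r+d)+L\big(\Phi(d)-\Phi(t)\big)\Big].
\]
For large $j$, these functions are convex, and their Monge-Amp\`ere measures are
\[
(1\mp\eps_jL)(1\pm4\eps_j/r^2)^{n-1}\mu .
\]
So the upper one is a supersolution and the lower one is a subsolution.

They enclose $u_j$ on the lateral boundary, since $|\psi_j|\le1$. They enclose it on $\{|t|=d\}$, since $\psi_j\to\psi$ there and $\psi$ is Lipschitz. The comparison principle gives
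\[
|\psi_j(t,x_0)-\psi(0,x_0)|\le C(r+d)+L\Phi(d)\quad\text{for }|t|\le d,
\]
uniformly in $x_0$. Choosing first $r$ and then $d$ small, we conclude that $\psi_j\to\psi$ uniformly in $Q_{3\theta}$.

Finally,
\[
P_{I+\eps H,-\eps\omega}=P+\eps\Big(\frac12x^\top Hx+t\,\omega\cdot x-(\operatorname{tr}H)\Phi\Big)+O(\eps^2).
\]
So \eqref{eq:taylor} shows that the conclusion holds for large $j$, a contradiction.
\end{proof}

For a centered function $u$ in $\Omega$, define
\[
e(h)=\inf\Big\{\sup_{Q_1}|h^{-1}u\circ T-P|:\ T\in\G_h,\ T\overline{Q_1}\subset\Omega\Big\}.
\]
If the supremum is at most $1/4$ for some $T$, then convexity gives
\begin{equation}\label{eq:incl}
S_{h/2}\subset TQ_1\subset S_{2h}.
\end{equation}

\begin{Proposition}\label{prop:decay}
There are $\eps_*,\kappa,C>0$ with the following property. Suppose $|\alpha-\alpha_*|\le\eps_*$, $u$ is centered, $S_{2R}\Subset\Omega$, and $0<h\le R$. If $e(R)<\eps_*$ and $\eta\le\eps_*$ on $[h,2R]$, then
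\[
e(h)\le C\Big(\frac hR\Big)^\kappa+C\sup_{h\le r\le2R}\Big(\frac hr\,\eta(r)\Big)^\kappa .
\]
\end{Proposition}

\begin{proof}
Let $h_k=\theta^kR$. As long as $h_k\ge h$, we construct $T_k\in\G_{h_k}$ and affine functions $\ell_k$ such that $u_k=h_k^{-1}u\circ T_k-\ell_k$ satisfies $|u_k-P|\le\eps_k$ in $Q_1$. Here
\[
\eps_0=\eps_*,\qquad \eps_{k+1}=\tfrac12\eps_k+C\eta(2h_k)^{1/n}.
\]
For small $\eps_*$, all $\eps_k$ are as small as we wish. The case $k=0$ is the hypothesis.

Suppose that $u_k$ is given. Since $-\ell_k$ supports $u_k$ at $0$, we have $|\ell_k(0)|\le\eps_k$ and $-\nabla\ell_k\cdot X\le P(X)+2\eps_k$ in $Q_1$. Taking $|X|=\sqrt{\eps_k}$ gives $|\ell_k|\le C\eps_k^{\kappa_0}$ in $Q_1$ for some $\kappa_0>0$. Thus
\begin{equation}\label{eq:ek}
e(h_k)\le C\eps_k^{\kappa_0},
\end{equation}
and \eqref{eq:incl} holds for $T_k$. Since $S_{2h_k}\subset4S_{h_k/2}$, \eqref{eq:scale} gives $|\M u_k-\mu|(Q_1)\le C\eta(2h_k)$.

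Let $\tilde u$ solve $\M\tilde u=\mu$ in $Q_1$ with $\tilde u=u_k$ on $\partial Q_1$; see \cite{Gu}. By comparison, $|\tilde u-P|\le\eps_k$. The Alexandrov estimate for two convex functions with the same boundary values, recalled in \cite[Section 2]{JTX}, gives
\[
|\tilde u-u_k|\le C\big(|Q_1|\,|\M u_k-\mu|(Q_1)\big)^{1/n}\le C\eta(2h_k)^{1/n}.
\]
Apply Lemma \ref{lem:flat} to $\tilde u$. Choose $T\in\G_1$ with $P_{A,\omega}\circ T=P$ and $|T-I|\le C\eps_k$, so that $TQ_\theta\subset Q_{2\theta}$. Then $T_{k+1}=T_kT\delta_\theta$ and $u_{k+1}=\theta^{-1}(u_k-\ell)\circ T\delta_\theta$ complete the induction.

The recursion gives
\[
\eps_k\le2^{-k}+C\max_{i<k}2^{(i-k)/2}\eta(2h_i)^{1/n}.
\]
For $h_{k+1}<h\le h_k$, dilation gives $e(h)\le e(h_k)/\theta$. The proposition now follows from \eqref{eq:ek}.
\end{proof}

We also need to compare the approximating models at consecutive scales. Suppose $e(h),e(2h)<\eps$, with $\eps$ small. Let $P_{A_h,\omega_h}=hP\circ T_h^{-1}$ and $P_{A_{2h},\omega_{2h}}$ be models given by maps that realize these bounds. Then $h^{-1}P_{A_{2h},\omega_{2h}}\circ T_h$ is a model within $3\eps$ of $P$ on $Q_1$. Restricting it to $t=0$, and then taking the part that is odd in $x$, we obtain
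\begin{equation}\label{eq:cauchy}
\big|A_h^{-1/2}A_{2h}A_h^{-1/2}-I\big|+(\det A_h)^a\,h^{a-\frac12}\big|A_h^{1/2}(\omega_{2h}-\omega_h)\big|\le C\eps .
\end{equation}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
After subtracting the tangent plane at $0$, we may assume that the solution is centered.

\step{Step 1. The case $-1<\alpha<0$.}
The bounds of Lemma \ref{lem:growth} are uniform on $\K$. They keep the minimizing $c$ in \eqref{eq:F} bounded, and they give $u^*(Y)\ge|Y|-C$. By dominated convergence, $u\mapsto\F_u(1)$ is continuous on the compact set $\K$. Let $[F_-,F_+]$ be the smallest interval containing its values. By \eqref{eq:inv}, we have $\F_u(h)\in[F_-,F_+]$ for every centered solution $u$ and every $h>0$.

Choose $u_\pm\in\K$ with $\F_{u_\pm}(1)=F_\pm$. Then $h=1$ is an extremum of $\F_{u_\pm}$. By Theorem \ref{thm:mono}, both $u_\pm$ are models. By \eqref{eq:inv}, $F_-=F_+=\F_P(1)$.

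Hence $\F_u$ is constant for every centered solution $u$. By Theorem \ref{thm:mono} again, $u$ is a model.

\step{Step 2. A consequence of compactness.}
For $\alpha=0$, the statement is the J\"orgens-Calabi-Pogorelov theorem, which applies to Alexandrov solutions by Theorem \ref{thm:caf}. So, if $-1<\alpha\le0$, every limit in Lemma \ref{lem:compact} is a model. Consequently,
\begin{equation}\label{eq:eto0}
e_j(h_j)\to0\quad\text{under the hypotheses of Lemma \ref{lem:compact}, if }-1<\alpha\le0 .
\end{equation}

\step{Step 3. Small positive $\alpha$.}
Take $\alpha_*=0$. By \eqref{eq:eto0}, there is $\alpha_0\in(0,\eps_*)$ such that every centered entire solution with $0<\alpha<\alpha_0$ satisfies $e(R)<\eps_*$ for all $R$. Letting $R\to\infty$ in Proposition \ref{prop:decay} gives $e(h)=0$ for all $h$.

By \eqref{eq:incl}, a minimizing sequence in the definition of $e(h)$ is precompact in $\G_h$. So $u$ agrees with a model on each $S_{h/2}$. These models coincide, since they agree near $0$.
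\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
\step{Step 1. Centering.}
The measure $\M u$ charges both half-spaces $\{\pm t>0\}$, and the boundary of the convex set $\{u^*<\infty\}$ is Lebesgue null. Hence there are interior points $Y_\pm$ of this set such that $\partial u^*(Y_\pm)$ meets $\{\pm t>0\}$. The image of the segment $[Y_-,Y_+]$ under $\partial u^*$ is connected, so it meets $\{t=0\}$.

After a translation in $x$ and the subtraction of a supporting plane, we may therefore assume that $u$ is centered and has bounded sections. These operations change a model by an affine function. Every affine function is $O(P_{A,\omega}^{\,a})$ at infinity, and $a<1$. So the conclusion is not affected.

\step{Step 2. Convergence of the models.}
The sections exhaust $\R^n$, so $\eta(h)\to0$ as $h\to\infty$. By Lemma \ref{lem:section}, $\mu(S_h)$ grows at least like a positive power of $h$. Hence $\eta(h)\le Ch^{-c}$ for large $h$. By \eqref{eq:eto0}, $e(R)\to0$ as $R\to\infty$. Letting $R\to\infty$ in Proposition \ref{prop:decay}, we obtain $e(h)\le Ch^{-\kappa}$ for large $h$ and some $\kappa>0$.

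Apply \eqref{eq:cauchy} along $h=2^k$. It shows first that $A_h$ converges to some $A>0$, with $|A_h-A|\le Ch^{-\kappa}$. Since $a>\frac12$, it then shows that $\omega_h$ converges to some $\omega$, with $|\omega_h-\omega|\le Ch^{\frac12-a-\kappa}$. It follows that $|u-P_{A,\omega}|\le Ch^{1-\kappa}$ on $S_{h/2}$. This is the asserted expansion.

Finally, suppose that the ratio of two models tends to $1$ at infinity. Restricting to $t=0$ shows that they have the same $A$. Restricting to the line $x=t\omega$ of one of them shows that they have the same $\omega$, because $\Phi(t)=o(t^2)$ as $|t|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Away from $\{t=0\}$, the result follows from Theorem \ref{thm:caf}. Let $X_0$ range over a compact subset of $\Omega\cap\{t=0\}$. Translate $X_0$ to $0$, subtract the tangent plane, and multiply $u$ by a constant so that $g(0)=1$. All estimates below are uniform in $X_0$.

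\step{Step 1. Convergence of the blow-ups.}
By strict convexity, $\operatorname{diam}S_h\to0$ as $h\to0$. So $\eta(h)\to0$, and \eqref{eq:eto0} gives $e(h)\to0$. For small $h$ and a suitable $T\in\G_h$, it follows that
\[
S_{h/16}\subset TQ_{1/8}\subset\tfrac12TQ_{1/2}\subset\tfrac12S_h .
\]
Hence $\operatorname{diam}S_h\le Ch^c$. Since $g$ is H\"older continuous, $\eta(h)\le Ch^{c'}$. Proposition \ref{prop:decay}, with a fixed small $R$, now gives $e(h)\le Ch^\kappa$. We may take $0<\kappa<a-\frac12$.

The section $S_R$ lies between two fixed balls, so $A_R$, $A_R^{-1}$ and $\omega_R$ are bounded. Apply \eqref{eq:cauchy} along $h=2^{-k}R$. We find that $A_h$ converges to a matrix $A$ with $C^{-1}I\le A\le CI$, and that $h^{a-\frac12}|\omega_h|\le Ch^\kappa$. Therefore
\[
u_h:=h^{-1}u\circ\delta_h\longrightarrow P_{A,0}\quad\text{locally uniformly as }h\to0 .
\]

\step{Step 2. The Hessian bounds.}
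Near the points $(\pm1,0)$, the function $P_{A,0}$ is smooth and uniformly convex. There the density of $\M u_h$ is uniformly positive and uniformly H\"older continuous. Theorem \ref{thm:caf} and the equation give
\[
C^{-1}I\le D^2u_h(\pm1,0)\le CI\quad\text{for small }h .
\]
Taking $h=|t|^{2+\alpha}$ and scaling back proves \eqref{eq:hess} at $X_0+(t,0)$. Such points fill a neighborhood of $\Omega'\cap\{t=0\}$, apart from the hyperplane itself.

In particular, $|D^2u|\le C|t|^\alpha$. Join two nearby points at distance $r$ by two segments in the $t$ direction, of length at most $3r$, and one segment of length at most $r$ in $\{|t|\ge r\}$. Since $u\in C^1$, integration along this path shows that $\nabla u$ changes by at most $Cr^{1+\alpha}$.
\end{proof}

\end{document}
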